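\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,esint}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}{Remark}[section]
\newtheorem{define}{Definition}[section]
\newtheorem{hypothesis}{Hypothesis}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\norm}[1]{\lVert #1 \rVert}
\newcommand{\tn}[1]{\lvert #1 \rvert_{\T}}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title[Zeroth law for the MHD system]{Stochastic magnetohydrodynamics system:\\ the zeroth law of turbulence with a smooth force independent of the viscosity}
\author{Claude}
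\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the magnetohydrodynamics system on the three-dimensional torus with viscosity and resistivity both equal to $\nu$. First, we construct one stationary random force, smooth in space and time and independent of $\nu$, for which the system has a smooth statistically stationary solution for every $\nu\in(0,1]$ with the following property: its mean energy is bounded uniformly in $\nu$, while its mean viscous and Ohmic dissipation rates converge to a positive constant as $\nu\to0$. Cross helicity is dissipated anomalously as well, and magnetic helicity is not. Second, we obtain a deterministic smooth force for which the same laws hold for the long-time averages of the unique Leray--Hopf solution starting from rest. Third, we treat energy injection by additive white noise. As consequences we derive the Politano--Pouquet $4/3$ law and a dissipative stationary solution of the ideal system that arises as an ideal limit.
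\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation from physics and real-world applications}
Magnetohydrodynamics (MHD) describes liquid metals and plasmas, from fusion devices to the solar wind. In most of these settings the viscosity and the resistivity are tiny, and yet kinetic and magnetic energy are turned into heat at a rate of order one. For ordinary fluids this observation is the zeroth law of turbulence, on which Kolmogorov's theory \cite{K41} rests. If a fluid of viscosity $\nu$ is stirred by a fixed smooth force and $u^{\nu}$ is its statistically stationary state, one expects
\begin{equation}\label{zeroth}
\sup_{\nu\in(0,1]}\E[\norm{u^{\nu}}_{L^{2}}^{2}]<\infty \qquad\text{and}\qquad \lim_{\nu\searrow0}\nu\,\E[\norm{\nabla u^{\nu}}_{L^{2}}^{2}]=\varepsilon>0.
\end{equation}
Both statements are needed. The stochastic heat equation satisfies the second one, but its energy is of order $\nu^{-1}$. Together they force a cascade: a smooth force does almost no work on high wavenumbers when the energy is bounded, and viscosity removes almost nothing from low wavenumbers, so the nonlinearity has to carry the energy from the one range to the other.

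For MHD there is ample numerical evidence of such a law (e.g. \cite{LBG17,MP09}). Mininni and Pouquet \cite{MP09} single it out as a central open problem, and it is the first motivation given by Yamazaki \cite{Y24} for his study of the stochastic MHD system. In this manuscript we prove that \eqref{zeroth} does occur in the three-dimensional (3D) MHD system. The main points are the following.
\begin{enumerate}
\item The force is $C^{\infty}$ in space and time and does not depend on $\nu$. The domain is the torus, so no boundary layers are involved, and the limit is taken over all $\nu\searrow0$, not along a sequence.
\item The law holds for stationary expectations. It also holds for long-time averages of the unique Leray--Hopf solution that starts from rest under a deterministic force.
\item Energy and cross helicity are dissipated anomalously, with equal viscous and Ohmic heating. The dissipation of magnetic helicity vanishes in the limit, as Taylor \cite{T74} predicted.
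\end{enumerate}

\subsection{The MHD system and past results}
Let $\T\triangleq\R/\Z$, let $\tn{a}$ be the distance from $a$ to $\Z$, and put $\ee(a)\triangleq e^{2\pi i a}$. We write $\norm{\cdot}$ and $\langle\cdot,\cdot\rangle$ for the spatial $L^{2}$-norm and inner product, and $L_{0}^{2}$ for the real mean-zero functions in $L^{2}(\T^{2})$. The space $C_{b}^{\infty}$ consists of the smooth functions on $\R\times\T^{d}$ all of whose space-time derivatives are bounded. The notations $A\lesssim B$ and $A=O(B)$ mean $\lvert A\rvert\leq CB$ with a constant $C$ that is independent of $\nu$ unless we say otherwise.

With velocity $u$, magnetic field $b$, total pressure $\Pi$ and unit magnetic Prandtl number, the forced MHD system on $\T^{3}$ reads
\begin{subequations}\label{MHD}
\begin{align}
&\partial_{t}u+(u\cdot\nabla)u-(b\cdot\nabla)b+\nabla\Pi=\nu\Delta u+f_{1}, &&\nabla\cdot u=0,\\
&\partial_{t}b+(u\cdot\nabla)b-(b\cdot\nabla)u=\nu\Delta b+f_{2}, &&\nabla\cdot b=0.
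\end{align}
\end{subequations}
All forces, data and solutions below are divergence-free and mean-zero. In the variables $z^{\pm}\triangleq u\pm b$ of Els\"asser \cite{E50} the system becomes
\begin{equation}\label{Elsasser}
\partial_{t}z^{\pm}+(z^{\mp}\cdot\nabla)z^{\pm}+\nabla\Pi=\nu\Delta z^{\pm}+f_{1}\pm f_{2}.
\end{equation}
Let $\nabla\times A=b$. For smooth solutions the total energy $\mathcal{E}\triangleq\frac12(\norm{u}^{2}+\norm{b}^{2})$, the cross helicity $\mathcal{H}_{u}\triangleq\langle u,b\rangle$ and the magnetic helicity $\mathcal{H}_{b}\triangleq\langle A,b\rangle$ satisfy
\begin{subequations}\label{balance}
\begin{align}
\tfrac{d}{dt}\mathcal{E}+\nu\norm{\nabla u}^{2}+\nu\norm{\nabla b}^{2}&=\langle f_{1},u\rangle+\langle f_{2},b\rangle,\label{balance E}\\
\tfrac{d}{dt}\mathcal{H}_{u}+2\nu\langle\nabla u,\nabla b\rangle&=\langle f_{1},b\rangle+\langle f_{2},u\rangle,\\
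\tfrac{d}{dt}\mathcal{H}_{b}+2\nu\langle\nabla\times b,b\rangle&=2\langle f_{2},A\rangle.
\end{align}
\end{subequations}

\begin{define}
\indent
\begin{enumerate}
\item A Leray--Hopf solution of \eqref{MHD} is a distributional solution $(u,b)$ in $C_{\mathrm{weak}}([0,\infty);L^{2})\cap L^{2}_{\mathrm{loc}}([0,\infty);H^{1})$ that satisfies \eqref{balance E}, integrated from time $0$, with ``$\leq$'' in place of ``$=$''.
\item A random solution on $\R\times\T^{3}$ is stationary if the joint law of the solution and the force is invariant under translations of time. It is adapted if its value at time $t$ is determined by the force up to time $t$.
\end{enumerate}
\end{define}

We first recall what is known for the ideal system $\nu=0$. Convex integration has produced weak solutions that violate the conservation of energy and cross helicity \cite{FLS21} or of magnetic helicity \cite{BBV20}, and \cite{Y24} obtained stochastic solutions that violate all three balance laws. Giardi and Sz\'ekelyhidi Jr. \cite{GS26} recently settled the flexible half of Onsager's conjecture with non-zero magnetic helicity. This technique does not exhibit its solutions as limits of Leray--Hopf solutions, so it gives no information on \eqref{zeroth}. For such limits Faraco and Lindberg \cite{FL20} proved Taylor's conjecture.

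For $\nu>0$, the rigorous examples concern passive scalars (e.g. \cite{AV25,DEIJ22,FM26,HPZZ23}) and the Navier--Stokes equations, which are \eqref{MHD} with $b\equiv0$. After the work of Jeong and Yoneda \cite{JY21} on $(2+\frac12)$-dimensional flows, Bru\`e and De Lellis \cite{BD23} obtained anomalous dissipation on a finite time interval, with forces that vary with $\nu$ and are bounded in H\"older spaces. Later constructions have Onsager-critical regularity \cite{BCCDS24,CP26} or steady forces that converge in $C^{\alpha}$, $\alpha<1$ \cite{JS24}. The result closest to ours is due to Cheskidov \cite{C23}. Along a sequence $\nu_{j}\to0$ he found time-periodic solutions that saturate the Doering--Foias bound \cite{DF02} on the long-time averaged dissipation; his forces depend on $\nu_{j}$ and converge in $C(\R;L^{2})$. For stationary solutions driven by white noise, Bedrossian, Coti Zelati, Punshon-Smith and Weber \cite{BCPW19} derived Kolmogorov's $4/5$ law under the assumption $\nu\E[\norm{u^{\nu}}^{2}]\to0$. We refer to \cite{D26,P26} for recent surveys. We know of no published proof of \eqref{zeroth} on $\T^{3}$ with a smooth force independent of $\nu$, for either system.

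\section{Statement of main results}

Our first result is the zeroth law for stationary solutions.

\begin{theorem}\label{Theorem 2.1}
Let $\varepsilon>0$. There exists a stationary ergodic random force $(f_{1},f_{2})$ on a probability space $(\Omega,\mathcal{F},\PP)$ that is independent of $\nu$, satisfies
\begin{equation}\label{smooth force}
\sup_{\omega\in\Omega}\norm{(f_{1},f_{2})(\omega)}_{C^{N}(\R\times\T^{3})}<\infty\qquad\forall\,N\in\mathbb{N},
\end{equation}
and has the following property. For every $\nu\in(0,1]$ the system \eqref{MHD} has a smooth, stationary, adapted solution $(u^{\nu},b^{\nu})$, and
\begin{subequations}\label{main}
\begin{gather}
\sup_{\nu\in(0,1]}\E\big[(\norm{u^{\nu}}^{2}+\norm{b^{\nu}}^{2})^{q}\big]<\infty\qquad\forall\,q\in[1,\infty),\label{main a}\\
\nu\E[\norm{\nabla u^{\nu}}^{2}]=\nu\E[\norm{\nabla b^{\nu}}^{2}]=\frac{\varepsilon}{2}+O(\nu^{\frac12}),\label{main b}\\
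2\nu\E[\langle\nabla u^{\nu},\nabla b^{\nu}\rangle]=\varepsilon+O(\nu^{\frac12}),\qquad 2\nu\E[\langle\nabla\times b^{\nu},b^{\nu}\rangle]=O(\nu^{\frac12}).\label{main c}
\end{gather}
\end{subequations}
\end{theorem}

The second result involves no probability. We write $\overline{Q}\triangleq\lim_{T\to\infty}\frac1T\int_{0}^{T}Q(t)dt$.

\begin{theorem}\label{Theorem 2.2}
Let $\varepsilon>0$. There exists a deterministic force $(f_{1},f_{2})\in C_{b}^{\infty}$ such that the following holds for every $\nu\in(0,1]$ and all smooth initial data independent of $x_{3}$, in particular for $u(0)=b(0)=0$. The system \eqref{MHD} has exactly one Leray--Hopf solution, and it is smooth. The averages below exist, do not depend on the data, and satisfy
\begin{equation*}
\overline{\norm{u}^{2}+\norm{b}^{2}}\lesssim1,\qquad \nu\overline{\norm{\nabla u}^{2}}=\nu\overline{\norm{\nabla b}^{2}}=\frac{\varepsilon}{2}+O(\nu^{\frac12}).
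\end{equation*}
\end{theorem}

In the third result the energy is supplied by an additive noise, as in \cite{Y24}. We let $e_{3}\triangleq(0,0,1)$.

\begin{theorem}\label{Theorem 2.3}
There exists a stationary random field $f$ that is independent of $\nu$, satisfies the bounds \eqref{smooth force}, and has the following property. Let $B$ be a two-sided cylindrical Wiener process on a separable Hilbert space $H$, independent of $f$, and let $G:H\to L_{0}^{2}$ be any Hilbert--Schmidt operator. Consider \eqref{MHD} with
\begin{equation*}
f_{1}dt=f\,dt+e_{3}G\,dB,\qquad f_{2}dt=-f\,dt+e_{3}G\,dB.
\end{equation*}
For every $\nu\in(0,1]$ there is a stationary, adapted, analytically weak solution with paths in $C(\R;L^{2})\cap L_{\mathrm{loc}}^{2}(\R;H^{1})$ such that
\begin{equation*}
\E[\norm{u^{\nu}}^{2}+\norm{b^{\nu}}^{2}]\lesssim1+\norm{G}_{HS}^{2},\qquad \nu\E[\norm{\nabla u^{\nu}}^{2}]=\nu\E[\norm{\nabla b^{\nu}}^{2}]=\tfrac12\norm{G}_{HS}^{2}+O(\nu^{\frac12}).
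\end{equation*}
\end{theorem}

We denote increments by $\delta_{r}h(x)\triangleq h(x+r)-h(x)$.

\begin{corollary}\label{Corollary 2.4}
The solutions of Theorem \ref{Theorem 2.1} have the following properties.
\begin{enumerate}
\item They obey the $4/3$ law of Politano and Pouquet \cite{PP98} in the range $\nu^{\frac12}\ll\ell\ll1$. Precisely, $\varepsilon^{+}\triangleq\lim_{\nu\searrow0}\nu\E[\norm{\nabla z^{+}}^{2}]$ equals $2\varepsilon$, and for all $\ell\in(0,1]$
\begin{equation*}
\frac1\ell\fint_{\mathbb{S}^{2}}\E\Big[\int_{\T^{3}}\lvert\delta_{\ell n}z^{+}\rvert^{2}\,\delta_{\ell n}z^{-}\cdot n\,dx\Big]dn=-\frac43\varepsilon^{+}+O\Big(\ell+\frac{\nu^{\frac12}}{\ell}\Big).
\end{equation*}
\item Along a sequence $\nu\searrow0$ they converge weakly in $L^{2}(\Omega\times[-T,T]\times\T^{3})$, for every $T$, to a stationary distributional solution $(u^{0},b^{0})$ of the ideal system with the same force. Its mean energy is finite and $\E[\langle f_{1},u^{0}\rangle+\langle f_{2},b^{0}\rangle]=\varepsilon$, so it violates the energy balance.
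\end{enumerate}
\end{corollary}

\begin{remark}
Let us state the limitations. We use that the viscosity equals the resistivity, that both equations are forced, and that the force depends on time. The solutions are independent of $x_{3}$. They attract all smooth solutions with this symmetry, but we do not claim stability under perturbations that depend on $x_{3}$. In Theorem \ref{Theorem 2.2} we bound the averaged energy and not its transient. The magnetic field is essential, and nothing is claimed for the Navier--Stokes equations.
\end{remark}

\begin{remark}
Several ingredients come from earlier work.
\begin{itemize}
\item The use of the third component as a passive scalar is from \cite{BD23,JY21}, and the alternation of injection and dissipation is from \cite{C23}. That the nonlinearity in \eqref{Elsasser} vanishes when one Els\"asser field does is classical \cite{E50}.
\item We measure dissipation by the separation of two noisy particles, through the formula of Drivas and Eyink \cite{DE17}; see also \cite{JS24}. Shears with random phases go back to Pierrehumbert \cite{P94}, and their two-point motion is studied in \cite{BCG23}. Stages that accumulate in finite time are used in \cite{DEIJ22}.
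\item A smooth source with a rough response, built from a lacunary series with small divisors, is a classical device in dynamics (e.g. \cite{F61}). The proof of Corollary \ref{Corollary 2.4} (1) follows the scheme of \cite{BCPW19}.
\end{itemize}
The new ingredient is a velocity field that dissipates at a rate independent of $\nu$ although its time derivative is $C^{\infty}$; see Remark \ref{Remark idea}.
\end{remark}

Sections \ref{Section 3} and \ref{Section 4} contain the proofs of Theorems \ref{Theorem 2.1} and \ref{Theorem 2.2}, and Section \ref{Section 5} those of Theorem \ref{Theorem 2.3} and Corollary \ref{Corollary 2.4}. Three standard lemmas are collected in Appendix \ref{Appendix}.

\section{Proof of Theorem \ref{Theorem 2.1}}\label{Section 3}

Let $v,F:\R\times\T^{2}\to\R^{2}$ be divergence-free, let $\theta,g:\R\times\T^{2}\to\R$, and set
\begin{equation}\label{ansatz}
u\triangleq\tfrac12(v,\theta),\quad b\triangleq\tfrac12(-v,\theta),\quad\Pi\triangleq0,\quad f_{1}\triangleq\tfrac12(F,g),\quad f_{2}\triangleq\tfrac12(-F,g).
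\end{equation}
Then $z^{+}=(0,\theta)$, $z^{-}=(v,0)$ and $(z^{+}\cdot\nabla)z^{-}=\theta\partial_{3}z^{-}=0$. Hence \eqref{Elsasser} is equivalent to
\begin{subequations}\label{reduced}
\begin{align}
\partial_{t}v&=\nu\Delta v+F,\label{heat}\\
\partial_{t}\theta+v\cdot\nabla\theta&=\nu\Delta\theta+g,\label{scalar}
\end{align}
\end{subequations}
and we have
\begin{equation}\label{dictionary}
\begin{gathered}
\norm{u}^{2}=\norm{b}^{2}=\tfrac14(\norm{v}^{2}+\norm{\theta}^{2}),\qquad\norm{\nabla u}^{2}=\norm{\nabla b}^{2}=\tfrac14(\norm{\nabla v}^{2}+\norm{\nabla\theta}^{2}),\\
\langle\nabla u,\nabla b\rangle=\tfrac14(\norm{\nabla\theta}^{2}-\norm{\nabla v}^{2}).
\end{gathered}
\end{equation}

\begin{remark}\label{Remark idea}
The limit $v^{0}$ of $v$ has to be rough, while $\partial_{t}v^{0}=F$ has to be smooth. The rough part of $v^{0}$ must therefore be almost frozen. We take it to be a horizontal shear made of very slowly travelling waves. Two difficulties follow. The shear can never be switched off. Moreover, viscosity erases it above a frequency $\nu^{-o(1)}$, far below the frequency $\nu^{-\frac12}$ at which $\theta$ is dissipated.

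We overcome both by adding vertical kicks that are so weak that they sum to a smooth field. A kick turns a horizontal separation of two particles into a much smaller vertical one, and the steep shear turns this into a horizontal separation larger than the first. Repeating the cycle carries the separation from the molecular scale up to order one in bounded time. The kicks are so short that the shear has no time to interfere with them.
\end{remark}

\subsection{Construction of the force}
For integers $j$ we define
\begin{equation}\label{parameters}
\begin{gathered}
\eta_{j}\triangleq4^{-j},\qquad\lambda_{j}\triangleq8^{j^{2}},\qquad\Lambda_{j}\triangleq\lambda_{j}^{2},\qquad\sigma_{j}\triangleq(\lambda_{j}\lambda_{j+1})^{-1},\\
\tau_{j}\triangleq\eta_{j}^{6},\qquad\delta_{j}\triangleq\eta_{j}^{15},\qquad\kappa_{j}\triangleq\eta_{j}^{-9}\lambda_{j}^{-1},
\end{gathered}
\end{equation}
so that
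\begin{equation}\label{ratios}
\lambda_{j+1}=8\eta_{j}^{-3}\lambda_{j},\qquad\lambda_{j-1}=8\eta_{j}^{3}\lambda_{j}.
\end{equation}
We choose $\nu_{j}\in[2^{-j^{3}},2^{1-j^{3}}]$, $j\geq1$, such that $1$ and the numbers $\varpi_{j}\triangleq2\pi\Lambda_{j}^{2}\nu_{j}$ are linearly independent over $\mathbb{Q}$. Only the levels $j\geq j_{0}$ will be used, where $j_{0}$ is a large universal integer. In particular we require for all $j\geq j_{0}$
\begin{equation}\label{large j}
\nu_{j}\leq\sigma_{j}^{2},\quad\lambda_{j+1}\nu_{j+1}\leq\tfrac12\lambda_{j}\nu_{j},\quad\varpi_{j}\leq1,\quad\kappa_{j}\leq\tfrac18,\quad2^{j}>(j+1)^{3}.
\end{equation}
We put $\sigma_{\ast}\triangleq\sigma_{j_{0}}$ and fix the following profiles.
\begin{itemize}
\item A function $0\leq\chi\in C_{c}^{\infty}((0,1))$ with $\int\chi=1$. For $I=[a,a+\ell]$ we set $\chi_{I}(s)\triangleq\ell^{-1}\chi((s-a)/\ell)$.
\item Mollified square waves $h_{j}\in C^{\infty}(\T)$. They have mean zero, equal $1$ on $[\eta_{j},\frac12-\eta_{j}]$ and $-1$ on $[\frac12+\eta_{j},1-\eta_{j}]$, and satisfy $\norm{h_{j}}_{C^{N}}\leq C_{N}\eta_{j}^{-N}$.
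\item A mean-zero $h_{\ast}\in C^{\infty}(\T)$ that is supported in $[-\frac{\sigma_{\ast}}{2},\frac{\sigma_{\ast}}{2}]$ and equals $1$ on $[-\frac{\sigma_{\ast}}{4},\frac{\sigma_{\ast}}{4}]$.
\end{itemize}

We build a random field $w(s,x)$ on $[0,1]\times\T^{2}$ out of four kinds of moves. Each move occupies a time interval $I$, and all random parameters of all moves are independent.
\begin{enumerate}
\item In a \emph{pause}, $w\triangleq0$.
\item In a \emph{$j$-shift}, $\lvert I\rvert=\delta_{j}$ and $w\triangleq(0,\chi_{I}(s)\,\xi\,h_{j}(x_{1}-\phi))$. Here $\phi$ is uniform on $\T$, and $\xi=l/\Lambda_{j+1}$ with $l$ uniform on $\{0,1,\dots,\Lambda_{j+1}/\Lambda_{j}-1\}$.
\item In a \emph{$j$-kick}, $\lvert I\rvert=\delta_{j}$ and $w\triangleq(0,\chi_{I}(s)\,\kappa_{j}\re[Z\ee(x_{1})])$, where $Z$ is uniform on the unit disc of $\mathbb{C}$.
\item In a \emph{scramble}, $\lvert I\rvert=\sigma_{\ast}/32$. We let $\psi(y)\triangleq\xi'h_{\ast}(y-\phi')+\xi''h_{\ast}(y-\phi'')$ with $\xi',\xi'',\phi',\phi''$ uniform on $[0,1]$. A horizontal scramble is $w\triangleq(\chi_{I}(s)\psi(x_{2}),0)$, and a vertical one is $w\triangleq(0,\chi_{I}(s)\psi(x_{1}))$.
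\end{enumerate}
A \emph{$j$-cycle} consists of a $j$-shift, a pause of length $\tau_{j}$ and a $j$-kick, in this order. The \emph{$j$-block} consists of a pause of length $\eta_{j}$ followed by $2^{j}$ $j$-cycles. We place the following, without gaps and ending at $s=1$:
\begin{equation}\label{order}
\dots,\ (j_{0}+1)\text{-block},\ j_{0}\text{-block},\ \text{horizontal, vertical and horizontal scramble}.
\end{equation}
The total length is less than $\frac12$, and we set $w\triangleq0$ before. We denote by $s_{j}$ the time at which the $j$-block starts.

Every move, extended by zero, is smooth, divergence-free and mean-zero. The space-time $C^{N}$-norm of a $j$-shift or $j$-kick is at most $C_{N}\eta_{j}^{-C_{N}}\lambda_{j}^{-1}$, and $\sum_{j}2^{j}\eta_{j}^{-C_{N}}\lambda_{j}^{-1}<\infty$. Thus $w$ is smooth, with deterministic bounds on all derivatives.

Let $(w_{n})_{n\in\Z}$ be copies of $w$, let $(\zeta_{n})_{n\in\Z}$ be uniform on $\{-1,1\}$, and let $(\varphi_{j})_{j\geq j_{0}}$ be uniform on $\T$. We take all of them independent and call their product space $(\Omega_{0},\PP_{0})$, with expectation $\E_{0}$. We define
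\begin{align}
W(t)&\triangleq\begin{cases}0&\text{if }t\in[3n,3n+1],\\-w_{n}(3n+2-t)&\text{if }t\in[3n+1,3n+2],\\\chi(t-3n-2)\int_{0}^{1}w_{n}(s)ds&\text{if }t\in[3n+2,3n+3],\end{cases}\label{define W}\\
U^{0}(t,y)&\triangleq\sum_{j\geq j_{0}}\lambda_{j}^{-1}\re\ee(\Lambda_{j}y+\varpi_{j}t+\varphi_{j}),\qquad v^{0}\triangleq(U^{0}(t,x_{2}),0)+W,\nonumber
\end{align}
and finally, with $\varrho(x)\triangleq\sqrt{24\varepsilon}\sin(2\pi x_{2})$,
\begin{equation}\label{define force}
F\triangleq\partial_{t}v^{0},\qquad g\triangleq\sum_{n\in\Z}\zeta_{n}\chi(t-3n)\varrho.
\end{equation}
The function $U^{0}$ is not Lipschitz in $y$. However, $\varpi_{j}\leq4\pi2^{12j^{2}-j^{3}}$ gives $\sum_{j}\varpi_{j}\Lambda_{j}^{N}<\infty$ for every $N$. Hence $F,g\in C_{b}^{\infty}$, with deterministic bounds.

Let $\mathsf{T}:\Omega_{0}\to\Omega_{0}$ shift the sequence $(w_{n},\zeta_{n})$ by one and add $3\varpi_{j}$ to $\varphi_{j}$. Applying $\mathsf{T}$ advances $(F,g)$ by three units of time. The map $\mathsf{T}$ is ergodic, being the product of a Bernoulli shift and an ergodic rotation. The force of Theorem \ref{Theorem 2.1} is given by \eqref{ansatz}, evaluated at time $t+\vartheta$, where $\vartheta$ is uniform on $[0,3)$ and independent of everything else. On $\Omega\triangleq\Omega_{0}\times[0,3)$ time translation is then the suspension flow $(\mathsf{T}_{t})_{t\in\R}$ of $\mathsf{T}$, which is measure-preserving and ergodic. In the rest of this section we work on $\Omega_{0}$. For every quantity $Q(t)$ that commutes with time translation we have
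\begin{equation}\label{suspension}
\E[Q]=\frac13\int_{0}^{3}\E_{0}[Q(t)]dt.
\end{equation}

The first proposition describes the solution $v^{\nu}(t)\triangleq\int_{-\infty}^{t}e^{\nu(t-s)\Delta}F(s)ds$ of \eqref{heat}. It belongs to $C_{b}^{\infty}$, with deterministic bounds that are uniform for $\nu$ in compact subsets of $(0,1]$.

\begin{proposition}\label{Proposition response}
We have $v^{\nu}=(U^{\nu},0)+W+R^{\nu}$, where $\sup_{t}\norm{R^{\nu}(t)}_{C^{1}}\lesssim\nu$ and
\begin{equation}\label{define Unu}
U^{\nu}(t,y)=\sum_{j\geq j_{0}}\lambda_{j}^{-1}\re[m_{j}\ee(\Lambda_{j}y+\varpi_{j}t+\varphi_{j})],\qquad m_{j}\triangleq\frac{i\nu_{j}}{i\nu_{j}+\nu}.
\end{equation}
Moreover $\lvert U^{\nu}\rvert\leq1$, $v^{\nu}\to v^{0}$ uniformly in $(\omega,t,x)$ as $\nu\searrow0$, and
\begin{subequations}\label{modulus}
\begin{align}
\lvert U^{\nu}(t,y)-U^{\nu}(t,y')\rvert&\leq20\lambda_{j+1}\max\{\tn{y-y'},\sigma_{j+1}\}&&\text{for all }j\geq j_{0},\label{modulus a}\\
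\lvert U^{\nu}(t,y)-U^{\nu}(t,y')\rvert&\leq20\lambda_{J+1}\tn{y-y'}&&\text{if }\nu>\nu_{J+1},\ J\geq j_{0}.\label{modulus b}
\end{align}
\end{subequations}
Finally,
\begin{equation}\label{v estimates}
\norm{v^{\nu}(t)}_{L^{\infty}}\lesssim1,\qquad\nu\norm{\nabla v^{\nu}(t)}^{2}\lesssim\nu^{\frac12}.
\end{equation}
\end{proposition}

\begin{proof}[Proof of Proposition \ref{Proposition response}]
The $j$-th wave is multiplied by $2\pi i\varpi_{j}/(2\pi i\varpi_{j}+4\pi^{2}\nu\Lambda_{j}^{2})=m_{j}$, which gives \eqref{define Unu}. By \eqref{define W}, $W$ has zero integral over each $[3n,3n+3]$. Hence $\mathcal{W}(t)\triangleq\int_{0}^{t}W(s)ds$ is bounded in every $H^{N}$. Integrating by parts twice in time, we find that the response to $\partial_{t}W$ is $W+R^{\nu}$ with
\begin{equation*}
R^{\nu}(t)=\nu\Delta\mathcal{W}(t)+\nu^{2}\int_{-\infty}^{t}e^{\nu(t-s)\Delta}\Delta^{2}\mathcal{W}(s)ds.
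\end{equation*}
On mean-zero functions $e^{\nu t\Delta}$ has norm $e^{-4\pi^{2}\nu t}$, so $\norm{R^{\nu}(t)}_{H^{3}}\lesssim\nu$.

We have $\lvert m_{j}\rvert\leq\min\{1,\nu_{j}/\nu\}$, and $m_{j}\to1$ as $\nu\searrow0$. This gives $\lvert U^{\nu}\rvert\leq1$ and the uniform convergence. Splitting the sum after the index $j+1$ bounds the left side of \eqref{modulus a} by $4\pi\lambda_{j+1}\tn{y-y'}+4\lambda_{j+2}^{-1}$, and $\lambda_{j+2}^{-1}=\lambda_{j+1}\sigma_{j+1}$. If $\nu>\nu_{J+1}$, then by \eqref{large j}
\begin{equation*}
\lvert\partial_{y}U^{\nu}\rvert\leq2\pi\sum_{j\leq J+1}\lambda_{j}+\frac{2\pi}{\nu_{J+1}}\sum_{j\geq J+2}\lambda_{j}\nu_{j}\leq6\pi\lambda_{J+1},
\end{equation*}
which is \eqref{modulus b}. The last estimate follows because $\sup_{J}\nu_{J}^{\frac12}\lambda_{J+1}^{2}<\infty$.
\end{proof}

Let $S(t,s)$ be the solution operator on $L_{0}^{2}$ of \eqref{scalar} with $g=0$ and $v=v^{\nu}$. Let $\bar{S}(t,s)$ be the one with $v=(U^{\nu},0)+W$. The next proposition is the heart of the proof.

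\begin{proposition}\label{Proposition key}
There exists a universal $c_{0}>0$ such that for all $\nu\in(0,\nu_{j_{0}}]$, $n\in\Z$, $\theta\in L_{0}^{2}$ and all values of the phases $(\varphi_{j})$,
\begin{equation*}
\E_{w_{n}}[\norm{\bar{S}(3n+2,3n+1)\theta}^{2}]\leq(1-c_{0})\norm{\theta}^{2},
\end{equation*}
where the expectation is taken over $w_{n}$ only.
\end{proposition}

We postpone its proof to Section \ref{Section key} and first deduce Theorem \ref{Theorem 2.1}. The scalar is
\begin{equation}\label{define theta}
\theta^{\nu}(t)\triangleq\int_{-\infty}^{t}S(t,s)g(s)ds.
\end{equation}
By Lemma \ref{Lemma A.1} (2) it solves \eqref{scalar} and lies in $C_{b}^{\infty}$. The formulas for $v^{\nu}$ and $\theta^{\nu}$ are causal and commute with time translation. Hence \eqref{ansatz} defines a smooth, stationary, adapted solution of \eqref{MHD}.

\subsection{Proof of \eqref{main a}}
We claim that there is $c>0$ such that for all $\nu\in(0,1]$, $s\leq t$ and deterministic $\theta\in L_{0}^{2}$,
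\begin{equation}\label{decay}
\E_{0}[\norm{S(t,s)\theta}^{2}]\lesssim e^{-c(t-s)}\norm{\theta}^{2}.
\end{equation}
By Lemma \ref{Lemma A.1} (1), (3) and the Cauchy--Schwarz inequality,
\begin{equation*}
\norm{(S-\bar{S})(3n+2,3n+1)\theta}\leq\norm{R^{\nu}}_{L^{\infty}}(2\nu)^{-\frac12}\norm{\theta}\lesssim\nu^{\frac12}\norm{\theta}.
\end{equation*}
Together with Proposition \ref{Proposition key}, this yields a $\nu_{\ast}>0$ such that for $\nu\leq\nu_{\ast}$
\begin{equation*}
\E_{w_{n}}[\norm{S(3n+2,3n+1)\theta}^{2}]\leq(1-\tfrac{c_{0}}{2})\norm{\theta}^{2}.
\end{equation*}
For $s\leq3n+1$ the function $S(3n+1,s)\theta$ does not depend on $w_{n}$. We may therefore apply the last inequality successively on all intervals $[3n+1,3n+2]\subset[s,t]$. In between, the norm does not increase. This proves \eqref{decay} for $\nu\leq\nu_{\ast}$. For $\nu\geq\nu_{\ast}$ it follows from Lemma \ref{Lemma A.1} (1).

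Since $S(t,s)$ is a contraction, \eqref{decay} gives $\E_{0}[\norm{S(t,s)\varrho}^{2q}]\lesssim e^{-c(t-s)}\norm{\varrho}^{2q}$ for $q\geq1$. By \eqref{define force}, \eqref{define theta} and Minkowski's inequality,
\begin{equation*}
\E_{0}[\norm{\theta^{\nu}(t)}^{2q}]^{\frac{1}{2q}}\lesssim\int_{-\infty}^{t}e^{-\frac{c(t-s)}{2q}}ds\lesssim q.
\end{equation*}
With \eqref{dictionary} and \eqref{v estimates} this proves \eqref{main a}.

\subsection{Proof of \eqref{main b} and \eqref{main c}}
For $t\in[0,1]$ we have
\begin{equation*}
\theta^{\nu}(t)=S(t,0)\theta^{\nu}(0)+\zeta_{0}\int_{0}^{t}\chi(s)S(t,s)\varrho\,ds.
\end{equation*}
The first term is independent of $\zeta_{0}$, so it does not contribute to $\E_{0}[\langle g(t),\theta^{\nu}(t)\rangle]$. On $[0,1]$ the field $W$ vanishes, and $\varrho$ depends only on $x_{2}$. Thus $\bar{S}(t,s)\varrho=e^{-4\pi^{2}\nu(t-s)}\varrho$, and Lemma \ref{Lemma A.1} (3) gives $\norm{S(t,s)\varrho-\varrho}\lesssim\nu$. As $\norm{\varrho}^{2}=12\varepsilon$,
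\begin{equation*}
\int_{0}^{3}\E_{0}[\langle g,\theta^{\nu}\rangle]dt=\norm{\varrho}^{2}\int_{0}^{1}\chi(t)\int_{0}^{t}\chi(s)ds\,dt+O(\nu)=6\varepsilon+O(\nu).
\end{equation*}
The energy identity for \eqref{scalar}, stationarity and \eqref{suspension} now give
\begin{equation}\label{theta dissipation}
\nu\E[\norm{\nabla\theta^{\nu}}^{2}]=\E[\langle g,\theta^{\nu}\rangle]=2\varepsilon+O(\nu).
\end{equation}
By \eqref{dictionary} and \eqref{v estimates}, this proves \eqref{main b} and the first part of \eqref{main c}. The second part follows from
\begin{equation*}
\nu\E[\lvert\langle\nabla\times b^{\nu},b^{\nu}\rangle\rvert]\leq\nu^{\frac12}\big(\nu\E[\norm{\nabla b^{\nu}}^{2}]\big)^{\frac12}\E[\norm{b^{\nu}}^{2}]^{\frac12}\lesssim\nu^{\frac12}.
\end{equation*}
It remains to prove Proposition \ref{Proposition key}.

\subsection{Proof of Proposition \ref{Proposition key}}\label{Section key}
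We fix $n$, the phases and $\nu$, and define $J\geq j_{0}$ by $\nu_{J+1}<\nu\leq\nu_{J}$. We write $w\triangleq w_{n}$ and
\begin{equation}\label{reversed U}
U(s,y)\triangleq-U^{\nu}(3n+2-s,y)=\sum_{i\geq j_{0}}\lambda_{i}^{-1}\re[\mu_{i}\ee(\Lambda_{i}y-\varpi_{i}s)].
\end{equation}
Here $\lvert\mu_{i}\rvert=\lvert m_{i}\rvert\leq1$ for all $i$, and $\lvert\mu_{i}\rvert\geq2^{-\frac12}$ for $i\leq J$. Let $\beta^{X},\beta^{Y}$ be $\sqrt{2\nu}$ times two standard planar Brownian motions, independent of each other and of $w$. Given $x\in\T^{2}$, we let $X$ solve
\begin{equation*}
dX=\big[(U(s,X_{2}),0)+w(s,X)\big]ds+d\beta^{X}\quad\text{on }[s_{J},1],\qquad X(s_{J})=x,
\end{equation*}
and let $Y$ solve the same problem with $\beta^{Y}$. We put $r\triangleq X-Y$. In this subsection $\PP$ and $\E$ refer to $(w,\beta^{X},\beta^{Y})$. We apply Lemma \ref{Lemma A.1} (4) on $[3n+1,3n+2-s_{J}]$. Since the norm does not increase afterwards,
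\begin{equation}\label{FDR used}
\norm{\theta}^{2}-\E[\norm{\bar{S}(3n+2,3n+1)\theta}^{2}]\geq\frac12\int_{\T^{2}}\E[\lvert\theta(X(1))-\theta(Y(1))\rvert^{2}]dx.
\end{equation}

The parameters of a move and the Brownian increments during it are independent of the past. We may thus estimate each cycle or move for fixed initial positions and then use the Markov property. By Doob's inequality, for any $s_{0}$ and $\ell,a>0$,
\begin{equation}\label{Doob}
\PP\Big(\max_{P\in\{X,Y\}}\sup_{s\in[s_{0},s_{0}+\ell]}\lvert\beta^{P}(s)-\beta^{P}(s_{0})\rvert>a\Big)\leq\frac{8\nu\ell}{a^{2}}.
\end{equation}
The inductive quantity is a lower bound $\sigma$ on $\tn{r_{2}}$.

\begin{hypothesis}\label{Hypothesis}
The level $j\in\{j_{0},\dots,J\}$ and the number $\sigma$ satisfy
\begin{subequations}
\begin{gather}
(\nu\eta_{j})^{\frac12}\leq\sigma\leq\sigma_{j},\label{hyp a}\\
\lvert U(s,y)-U(s,y')\rvert\leq20\lambda_{j+1}\max\{\tn{y-y'},\sigma\}\qquad\forall\,s,y,y'.\label{hyp b}
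\end{gather}
\end{subequations}
\end{hypothesis}

By \eqref{modulus b}, Hypothesis \ref{Hypothesis} holds for $j=J$ and all $\sigma\in[(\nu\eta_{J})^{\frac12},\sigma_{J}]$. This interval is not empty because $\nu\leq\nu_{J}\leq\sigma_{J}^{2}$. By \eqref{modulus a} and $\nu\leq\nu_{j+1}\leq\sigma_{j+1}^{2}$, it also holds for $j<J$ and all $\sigma\in[\sigma_{j+1},\sigma_{j}]$.

\begin{proposition}\label{Proposition cycle}
Assume Hypothesis \ref{Hypothesis}, and suppose that $\tn{r_{2}}\geq\sigma$ at the start of a $j$-cycle. Then $\tn{r_{2}}\geq2\sigma$ at its end with probability at least $1-C\eta_{j}$. The constant $C$ is universal and does not depend on $j_{0}$.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{Proposition cycle}]
We drop the index $j$ from $\eta,\tau,\delta,\kappa$. All constants in this proof are absolute, and $\eta$ is as small as we wish. Let the cycle start at time $t_{0}$ and the kick at time $t_{1}$. The cycle has length at most $2\tau$. By \eqref{Doob} and \eqref{hyp a}, outside an event of probability $16\nu\tau\eta^{-4}\sigma^{-2}\leq16\eta$ we have
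\begin{equation}\label{small noise}
\lvert\beta^{P}(s)-\beta^{P}(t_{0})\rvert\leq\eta^{2}\sigma\qquad\text{throughout the cycle, for }P\in\{X,Y\}.
\end{equation}
We fix Brownian paths that satisfy \eqref{small noise}. Over any subinterval the noise then changes $r$ by at most $4\eta^{2}\sigma$. In a cycle $w$ is vertical, and $\lvert U\rvert\leq1$. Therefore, whatever the values of $\phi,\xi,Z$,
\begin{equation}\label{horizontal motion}
X_{1}\text{ and }Y_{1}\text{ each vary by at most }2\tau+2\eta^{2}\sigma\leq\eta^{2}\text{ during the cycle}.
\end{equation}
We will show that
\begin{equation*}
d\triangleq\max\{\kappa\tn{r_{1}(t_{1})},\tn{r_{2}(t_{1})}\}
\end{equation*}
is large, and then that the kick converts $d$ into vertical separation.

\medskip
\noindent\emph{Step 1: $d\geq\sigma/\eta$ with probability at least $1-C\eta$ in $(\phi,\xi)$.}
If $\tn{r_{1}(t_{0})}\geq\eta$, then \eqref{horizontal motion} gives $d\geq\kappa\eta/2\geq\sigma/\eta$, because $\sigma\leq\lambda_{j}^{-1}$. So we assume $\tn{r_{1}(t_{0})}<\eta$.

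Outside a set of $\phi$ of measure $12\eta$, the point $X_{1}(t_{0})-\phi$ has distance at least $3\eta$ from $\{0,\frac12\}$. We fix such a $\phi$. By \eqref{horizontal motion}, $h_{j}(X_{1}-\phi)$ and $h_{j}(Y_{1}-\phi)$ are then equal to one constant $\varsigma\in\{-1,1\}$ throughout the shift, and $\varsigma$ does not depend on $\xi$. Thus the shift acts on both particles as the same translation. During the pause we have
\begin{equation*}
X_{2}(s)=\bar{X}(s)+\varsigma\xi,\qquad Y_{2}(s)=\bar{Y}(s)+\varsigma\xi,
\end{equation*}
where $\bar{X}(s)\triangleq X_{2}(t_{0})+\beta_{2}^{X}(s)-\beta_{2}^{X}(t_{0})$, and $\bar{Y}$ is defined likewise. We lift the trajectories to $\R^{2}$ so that $\rho\triangleq r_{2}(t_{0})\in[-\frac12,\frac12]$. Then $\lvert\rho\rvert\geq\sigma$ and
\begin{equation}\label{r2 constant}
\lvert r_{2}(s)-\rho\rvert\leq4\eta^{2}\sigma\leq4\eta^{2}\lvert\rho\rvert\qquad\text{for }s\in[t_{0},t_{1}].
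\end{equation}
If $\lvert\rho\rvert\geq2\sigma/\eta$, then $d\geq\sigma/\eta$ and we are done. Otherwise \eqref{hyp a} and \eqref{ratios} give
\begin{equation}\label{linear regime}
\Lambda_{j}\lvert\rho\rvert\leq2\eta^{-1}\Lambda_{j}\sigma_{j}=\eta^{2}/4.
\end{equation}

We now compute $r_{1}(t_{1})$ as a function of $\xi$. By \eqref{hyp b}, \eqref{r2 constant} and \eqref{ratios}, the drift accumulated by $r_{1}$ during the shift is at most
\begin{equation}\label{shift error}
40\delta\lambda_{j+1}\lvert\rho\rvert=320\eta^{6}\lambda_{j}\tau\lvert\rho\rvert.
\end{equation}
By \eqref{reversed U}, the drift accumulated during the pause $I$ equals $\sum_{i}\re[c_{i}\ee(\varsigma\Lambda_{i}\xi)]$, where the coefficients
\begin{equation*}
c_{i}\triangleq\lambda_{i}^{-1}\mu_{i}\int_{I}\ee(\Lambda_{i}\bar{Y}(s)-\varpi_{i}s)\big[\ee(\Lambda_{i}r_{2}(s))-1\big]ds
\end{equation*}
do not depend on $\xi$. We distinguish three ranges of $i$.
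\begin{itemize}
\item If $i>j$, then $\Lambda_{i}\xi\in\Z$, so these terms do not depend on $\xi$.
\item If $i<j$, then $\lvert c_{i}\rvert\leq4\pi\lambda_{i}\tau\lvert\rho\rvert$. By \eqref{ratios} these terms add up to at most $64\pi\eta^{3}\lambda_{j}\tau\lvert\rho\rvert$.
\item If $i=j$, then the first factor of the integrand varies by $O(\eta^{2})$ on $I$, due to \eqref{small noise}, $\Lambda_{j}\sigma\leq1$ and $\varpi_{j}\leq1$. The second factor is $2\pi\sqrt{-1}\,\Lambda_{j}\rho(1+O(\eta^{2}))$ by \eqref{r2 constant} and \eqref{linear regime}. Since $2^{-\frac12}\leq\lvert\mu_{j}\rvert\leq1$,
\begin{equation}\label{cj}
\lambda_{j}\tau\lvert\rho\rvert\leq\lvert c_{j}\rvert\leq7\lambda_{j}\tau\lvert\rho\rvert\leq\tfrac18.
\end{equation}
\end{itemize}
Let $M\triangleq\Lambda_{j+1}/\Lambda_{j}=64\eta^{-6}$, so that $\Lambda_{j}\xi=l/M$. Combining the three ranges with \eqref{shift error}, we find real numbers $a,\alpha$ that are independent of $l$ and satisfy
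\begin{equation*}
\big\lvert r_{1}(t_{1})-a-\lvert c_{j}\rvert\cos(2\pi l/M+\alpha)\big\rvert\leq\eta^{2}\lvert c_{j}\rvert.
\end{equation*}
Because $\lvert c_{j}\rvert\leq\frac18$, the event $\tn{r_{1}(t_{1})}\leq\eta^{2}\lvert c_{j}\rvert$ confines the cosine to a single interval of length $4\eta^{2}$. By Lemma \ref{Lemma A.2} its probability is at most $2\eta+2/M\leq3\eta$. Outside this event, \eqref{cj} and \eqref{parameters} give
\begin{equation*}
d\geq\kappa\eta^{2}\lambda_{j}\tau\sigma=\sigma/\eta.
\end{equation*}

\medskip
\noindent\emph{Step 2: if $d\geq\sigma/\eta$, then $\tn{r_{2}(t_{1}+\delta)}\geq2\eta d$ with probability at least $1-24\eta$ in $Z$.}
We choose new lifts with $r(t_{1})\in[-\frac12,\frac12]^{2}$. Let $I\triangleq[t_{1},t_{1}+\delta]$ and
\begin{equation*}
D_{1}\triangleq\kappa\sup_{s\in I}\lvert r_{1}(s)-r_{1}(t_{1})\rvert,\qquad D_{2}\triangleq\sup_{s\in I}\lvert r_{2}(s)\rvert.
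\end{equation*}
The noise changes $r$ by at most $4\eta^{2}\sigma\leq\eta^{2}d$. Also $20\delta\lambda_{j+1}\kappa=160\eta^{3}\leq\eta^{2}$. The equations for $r_{1}$ and $r_{2}$, together with \eqref{hyp b}, therefore give
\begin{equation*}
D_{1}\leq\eta^{2}\max\{D_{2},d\}+\eta^{2}d,\qquad D_{2}\leq d+2\pi(d+D_{1})+\eta^{2}d.
\end{equation*}
Hence $D_{1}\leq11\eta^{2}d$ for every $Z$. Put
\begin{equation*}
\mathfrak{a}\triangleq\ee(X_{1}(t_{1}))-\ee(Y_{1}(t_{1})),\qquad\text{so that}\qquad4\lvert r_{1}(t_{1})\rvert\leq\lvert\mathfrak{a}\rvert\leq2\pi\lvert r_{1}(t_{1})\rvert.
\end{equation*}
We write $\ee(X_{1})-\ee(Y_{1})=\ee(Y_{1})(\ee(r_{1})-1)$ and use \eqref{horizontal motion} to obtain
\begin{equation*}
\kappa\lvert\ee(X_{1}(s))-\ee(Y_{1}(s))-\mathfrak{a}\rvert\leq2\pi D_{1}+4\pi^{2}\eta^{2}d\leq C\eta^{2}d\qquad\text{for }s\in I.
\end{equation*}
Since $\int\chi_{I}=1$, it follows that
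\begin{equation*}
\lvert r_{2}(t_{1}+\delta)-r_{2}(t_{1})-\kappa\re[Z\mathfrak{a}]\rvert\leq C\eta^{2}d\leq\eta d.
\end{equation*}
So the claim can fail only if
\begin{equation}\label{bad kick}
\tn{r_{2}(t_{1})+\kappa\re[Z\mathfrak{a}]}\leq3\eta d.
\end{equation}
Suppose first that $\kappa\lvert\mathfrak{a}\rvert\leq d/4$. Then $\kappa\lvert r_{1}(t_{1})\rvert<d$, so $\lvert r_{2}(t_{1})\rvert=d$. The left side of \eqref{bad kick} is at least $3d/4$, and \eqref{bad kick} is impossible. Suppose next that $\kappa\lvert\mathfrak{a}\rvert>d/4$. Then $\kappa\re[Z\mathfrak{a}]$ takes values in $[-\frac14,\frac14]$ by \eqref{large j}, and its density is at most $(\kappa\lvert\mathfrak{a}\rvert)^{-1}\leq4/d$. Hence \eqref{bad kick} has probability at most $24\eta$.

The two steps together give $\tn{r_{2}(t_{1}+\delta)}\geq2\eta d\geq2\sigma$ with the stated probability.
\end{proof}

\subsubsection{Separation up to order one}
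At the end of the pause that opens the $J$-block, $r_{2}$ is a centered Gaussian of variance $4\nu\eta_{J}$. A standard Gaussian has modulus in $[\frac12,2]$ with probability greater than $\frac12$. Hence $\tn{r_{2}}\geq(\nu\eta_{J})^{\frac12}$ with probability at least $\frac12$.

Put $\sigma^{(0)}\triangleq(\nu\eta_{J})^{\frac12}$ if $j=J$, and $\sigma^{(0)}\triangleq\sigma_{j+1}$ if $j<J$. In both cases $\sigma^{(0)}\geq2^{-(j+1)^{3}}$. Suppose that $\tn{r_{2}}\geq\sigma^{(0)}$ at the start of the first cycle of the $j$-block. We apply Proposition \ref{Proposition cycle} to its $2^{j}$ cycles with
\begin{equation*}
\sigma=\min\{2^{k}\sigma^{(0)},\sigma_{j}\},\qquad k=0,\dots,2^{j}-1.
\end{equation*}
By \eqref{large j} the last of these values is $\sigma_{j}$. Thus $\tn{r_{2}}\geq2\sigma_{j}$ at the end of the block, outside an event of conditional probability $C2^{j}\eta_{j}$.

During the pause that opens the $(j-1)$-block, $r_{2}$ changes only through the noise. By Chebyshev's inequality we still have $\tn{r_{2}}\geq\sigma_{j}$ at its end, outside an event of conditional probability $4\nu\eta_{j-1}\sigma_{j}^{-2}\leq4\eta_{j-1}$. We iterate from $j=J$ down to $j=j_{0}$ and use $2^{j}\eta_{j}=2^{-j}$. For $j_{0}$ large this gives
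\begin{equation}\label{separation}
\PP\big(\tn{r_{2}}\geq\sigma_{\ast}\text{ at the end of the }j_{0}\text{-block}\big)\geq\frac12\Big(1-C\sum_{j\geq j_{0}}2^{-j}\Big)\geq\frac14,
\end{equation}
uniformly in $x$, $\nu$ and the phases.

\subsubsection{The three scrambles}
Consider a scramble. Let $k$ be the index of the coordinate on which its field depends, and let $k'$ be the other index. Suppose that $\tn{r_{k}}\geq\sigma_{\ast}$ at its start. Let $\mathcal{A}$ be the event that $\beta^{X}$ and $\beta^{Y}$ stay within $\sigma_{\ast}/32$ of their initial values during the scramble. By \eqref{Doob} and $\nu\leq\sigma_{\ast}^{2}$ we have $\PP(\mathcal{A})\geq\frac12$. On $\mathcal{A}$ the coordinates $X_{k}$ and $Y_{k}$ move by at most $\sigma_{\ast}/16$, because $w_{k}=0$ and $\lvert U\rvert\leq1$.

Independently of $\mathcal{A}$, with probability $\sigma_{\ast}^{2}/16$ the points $\phi'$ and $\phi''$ lie within $\sigma_{\ast}/8$ of the initial values of $X_{k}$ and $Y_{k}$, respectively. When both events occur,
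\begin{equation*}
\psi(X_{k}(s))=\xi'\quad\text{and}\quad\psi(Y_{k}(s))=\xi''\qquad\text{throughout the scramble}.
\end{equation*}
The final values of $X_{k'}$ and $Y_{k'}$ are then $\xi'$ and $\xi''$ plus quantities that do not depend on $(\xi',\xi'')$. Indeed, in a vertical scramble the only other contribution is the noise. In a horizontal scramble there is also the integral of $U$ along the second coordinate, and that coordinate moves by the noise alone. Consequently, conditionally on the noise and on $(\phi',\phi'')$, the final pair $(X_{k'},Y_{k'})$ is uniform on $\T^{2}$. In particular its law dominates $c_{1}$ times Lebesgue measure, where $c_{1}\triangleq\sigma_{\ast}^{2}/32$.

We apply this along \eqref{order}. By \eqref{separation}, after the first scramble $\tn{r_{1}}\geq\frac14\geq\sigma_{\ast}$ with probability at least $c_{1}/8$. After the second scramble the law of $(X_{2},Y_{2})$ therefore dominates $c_{1}^{2}/8$ times Lebesgue measure. The third scramble makes $(X_{1},Y_{1})$ conditionally uniform on the events above, provided that $\tn{r_{2}}\geq\sigma_{\ast}$ at its start. On $\mathcal{A}$ it translates $X_{2}$ and $Y_{2}$ by Brownian increments of size at most $\sigma_{\ast}/32$, and these are independent of the starting point. As $\sigma_{\ast}+\sigma_{\ast}/16\leq\frac14$, we conclude that for every Borel function $\Phi\geq0$ on $\T^{2}\times\T^{2}$
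\begin{equation*}
\E[\Phi(X(1),Y(1))]\geq\frac{c_{1}^{3}}{8}\iint_{\{\tn{y_{2}-y_{2}'}\geq\frac14\}}\Phi(y,y')\,dy\,dy'.
\end{equation*}
We take $\Phi(y,y')=\lvert\theta(y)-\theta(y')\rvert^{2}$ and use \eqref{FDR used} and Lemma \ref{Lemma A.3}. This proves Proposition \ref{Proposition key} with $c_{0}=c_{1}^{3}/48$, and completes the proof of Theorem \ref{Theorem 2.1}.

\section{Proof of Theorem \ref{Theorem 2.2}}\label{Section 4}

\subsection{Choice of the force}
By Birkhoff's theorem for $(\mathsf{T}_{t})$, there is an $\omega\in\Omega$ such that for all rational $\nu\in(0,1]$
\begin{equation}\label{Birkhoff}
\overline{Q^{\nu}(\omega)}=\E[Q^{\nu}]\qquad\text{for }Q^{\nu}\in\{\norm{v^{\nu}}^{2},\norm{\theta^{\nu}}^{2},\norm{\nabla v^{\nu}}^{2},\norm{\nabla\theta^{\nu}}^{2}\}.
\end{equation}
We take the realization $(f_{1},f_{2})(\omega)$ as our force and extend \eqref{Birkhoff} to all $\nu$.

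Let $\nu,\nu'\in[\nu_{-},1]$ with $\nu_{-}>0$, and let the constants in this paragraph depend on $\nu_{-}$. By Lemma \ref{Lemma A.1} (2), the functions $v^{\nu}$ and $\theta^{\nu}$ are bounded in every $C^{N}$, uniformly in $\nu$, $t$ and $\omega$. The differences satisfy
\begin{align*}
(\partial_{t}-\nu\Delta)(v^{\nu}-v^{\nu'})&=(\nu-\nu')\Delta v^{\nu'},\\
(\partial_{t}+v^{\nu}\cdot\nabla-\nu\Delta)(\theta^{\nu}-\theta^{\nu'})&=(\nu-\nu')\Delta\theta^{\nu'}-(v^{\nu}-v^{\nu'})\cdot\nabla\theta^{\nu'}.
\end{align*}
By Duhamel's formula and Lemma \ref{Lemma A.1} (1), both differences are $O(\lvert\nu-\nu'\rvert)$ in $L^{2}$. By interpolation they are $O(\lvert\nu-\nu'\rvert^{\frac12})$ in $H^{1}$. Thus each $Q^{\nu}(t,\omega)$ is continuous in $\nu$, uniformly in $(t,\omega)$, and \eqref{Birkhoff} holds for every $\nu\in(0,1]$. By Theorem \ref{Theorem 2.1} and \eqref{dictionary}, the time averages of $(u^{\nu},b^{\nu})(\omega)$ have the required properties.

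\subsection{The initial-value problem}
Consider smooth data independent of $x_{3}$. The horizontal components solve the two-dimensional MHD system, which has a global smooth solution \cite{ST83}. The third components then solve linear parabolic equations. This gives a global smooth solution of \eqref{MHD}. By the usual weak-strong uniqueness argument, that is, Gronwall's inequality for the energy of the difference, it is the only Leray--Hopf solution.

We write its Els\"asser fields as $z^{+}=(y^{+},\theta^{\nu}+p^{+})$ and $z^{-}=(v^{\nu}+y^{-},p^{-})$. Subtracting \eqref{reduced} from \eqref{Elsasser} gives
\begin{align*}
\partial_{t}y^{+}+((v^{\nu}+y^{-})\cdot\nabla)y^{+}+\nabla\Pi-\nu\Delta y^{+}&=0,\\
\partial_{t}y^{-}+(y^{+}\cdot\nabla)y^{-}+\nabla\Pi-\nu\Delta y^{-}&=-(y^{+}\cdot\nabla)v^{\nu},\\
\partial_{t}p^{+}+(v^{\nu}+y^{-})\cdot\nabla p^{+}-\nu\Delta p^{+}&=-y^{-}\cdot\nabla\theta^{\nu},\\
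\partial_{t}p^{-}+y^{+}\cdot\nabla p^{-}-\nu\Delta p^{-}&=0.
\end{align*}
All four unknowns have mean zero, and $\nabla v^{\nu}$ and $\nabla\theta^{\nu}$ are bounded for fixed $\nu$. Each right side involves only an unknown from an earlier line. Taking the $L^{2}$ energy estimates in the listed order and using Poincar\'e's inequality, we obtain $y^{\pm},p^{\pm}\in L^{2}(0,\infty;H^{1})$. By the Cauchy--Schwarz inequality, the time averages in Theorem \ref{Theorem 2.2} exist and agree with those of $(u^{\nu},b^{\nu})(\omega)$. This proves Theorem \ref{Theorem 2.2}.

\section{Proof of Theorem \ref{Theorem 2.3} and Corollary \ref{Corollary 2.4}}\label{Section 5}

In this section all fields are the stationary ones on $\Omega$. The bound \eqref{decay} is uniform in $s$ and $t$, so it holds with $\E$ in place of $\E_{0}$.

\subsection{Proof of Theorem \ref{Theorem 2.3}}
We take $f\triangleq\frac12(F,0)$ and use \eqref{ansatz} with the same $v^{\nu}$. Equation \eqref{scalar} is replaced by
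\begin{equation*}
d\theta+(v^{\nu}\cdot\nabla\theta-\nu\Delta\theta)dt=2G\,dB.
\end{equation*}
Conditionally on $F$, this is a linear equation with smooth deterministic coefficients. It is solved by the Wiener integral $\theta(t)\triangleq2\int_{-\infty}^{t}S(t,s)G\,dB(s)$, whose paths lie in $C(\R;L^{2})\cap L^{2}_{\mathrm{loc}}(\R;H^{1})$ (e.g. \cite[Theorem 4.2.4]{LR15}). This solution is stationary and adapted.

Let $(\mathfrak{e}_{k})$ be an orthonormal basis of $H$. It\^o's isometry and \eqref{decay} give
\begin{equation*}
\E[\norm{\theta(0)}^{2}]=4\sum_{k}\int_{0}^{\infty}\E[\norm{S(0,-s)G\mathfrak{e}_{k}}^{2}]ds\lesssim\norm{G}_{HS}^{2}.
\end{equation*}
The operators $S(0,-s)$ and $S(s,0)$ have the same law. Hence, by Lemma \ref{Lemma A.1} (1),
\begin{equation*}
\nu\E[\norm{\nabla\theta(0)}^{2}]=4\sum_{k}\E\Big[\nu\int_{0}^{\infty}\norm{\nabla S(s,0)G\mathfrak{e}_{k}}^{2}ds\Big]=2\norm{G}_{HS}^{2}.
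\end{equation*}
The theorem follows from \eqref{dictionary} and \eqref{v estimates}.

\subsection{Proof of Corollary \ref{Corollary 2.4}}
(1) Since $z^{+}=(0,\theta^{\nu})$, the identity $\varepsilon^{+}=2\varepsilon$ follows from \eqref{theta dissipation}. We write $\theta=\theta^{\nu}$, let a prime denote evaluation at $x+r$, and put
\begin{equation*}
\Gamma(r)\triangleq\E[\langle\theta,\theta'\rangle],\qquad\mathcal{S}(r)\triangleq\E\Big[\int_{\T^{3}}\lvert\delta_{r}\theta\rvert^{2}\delta_{r}z^{-}dx\Big].
\end{equation*}
Because $z^{-}$ is divergence-free,
\begin{equation*}
\nabla_{r}\cdot\mathcal{S}=-2\E[\langle\theta,\delta_{r}z^{-}\cdot\nabla\theta'\rangle]=-2\E[\langle\theta,z^{-\prime}\cdot\nabla\theta'\rangle+\langle\theta',z^{-}\cdot\nabla\theta\rangle].
\end{equation*}
By stationarity $\Gamma$ does not depend on time, so \eqref{scalar} yields
\begin{equation*}
\nabla_{r}\cdot\mathcal{S}=-4\nu\Delta_{r}\Gamma-2\E[\langle g,\theta'\rangle+\langle g',\theta\rangle]=-4\nu\Delta_{r}\Gamma-4\varepsilon^{+}+O(\lvert r\rvert+\nu).
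\end{equation*}
In the last step we used \eqref{theta dissipation}, \eqref{main a} and the smoothness of $g$. The same two estimates give $\nu\lvert\nabla_{r}\Gamma\rvert\leq\nu\E[\norm{\theta}\norm{\nabla\theta}]\lesssim\nu^{\frac12}$. We integrate over $\{\lvert r\rvert\leq\ell\}$, apply the divergence theorem and divide by $4\pi\ell^{3}$ to obtain the claim.

(2) By \eqref{main a}, $\theta^{\nu}(0)$ converges weakly in $L^{2}(\Omega;L_{0}^{2})$ to some $\Theta$ along a sequence $\nu\searrow0$. We put $\theta^{0}(t,\omega)\triangleq\Theta(\mathsf{T}_{t}\omega)$. Since $\theta^{\nu}(t,\omega)=\theta^{\nu}(0,\mathsf{T}_{t}\omega)$, we have $\theta^{\nu}\rightharpoonup\theta^{0}$ in $L^{2}(\Omega\times[-T,T]\times\T^{2})$ for every $T$. By Proposition \ref{Proposition response}, $v^{\nu}\to v^{0}$ uniformly. So we can pass to the limit in the weak formulation of \eqref{reduced}, multiplied by the indicator of any event. Using a countable dense set of test functions, we find that $(v^{0},\theta^{0})$ solves \eqref{reduced} with $\nu=0$ almost surely. Then \eqref{ansatz} defines a stationary solution $(u^{0},b^{0})$ of the ideal system with finite mean energy. Finally, \eqref{balance E} and \eqref{main b} give
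\begin{equation*}
\E[\langle f_{1},u^{0}\rangle+\langle f_{2},b^{0}\rangle]=\lim_{\nu\searrow0}\nu\E[\norm{\nabla u^{\nu}}^{2}+\norm{\nabla b^{\nu}}^{2}]=\varepsilon.
\end{equation*}
For a stationary solution that satisfies the ideal energy balance, the left side would be zero.

\appendix
\section{Preliminaries}\label{Appendix}

\begin{lemma}\label{Lemma A.1}
Let $v,\bar{v}\in C_{b}^{\infty}$ be divergence-free vector fields on $\T^{2}$, and let $S,\bar{S}$ be the corresponding solution operators of $\partial_{t}\theta+v\cdot\nabla\theta=\nu\Delta\theta$ on $L_{0}^{2}$. For $s\leq t$ and $\theta\in L_{0}^{2}$ the following hold.
\begin{enumerate}
\item $\norm{S(t,s)\theta}^{2}+2\nu\int_{s}^{t}\norm{\nabla S(t',s)\theta}^{2}dt'=\norm{\theta}^{2}$, and $\norm{S(t,s)\theta}\leq e^{-4\pi^{2}\nu(t-s)}\norm{\theta}$.
\item If $g\in C_{b}^{\infty}$ has zero spatial mean, then $\int_{-\infty}^{t}S(t,s)g(s)ds$ solves \eqref{scalar} and lies in $C_{b}^{\infty}$. Its bounds depend only on those of $v$ and $g$ and on a positive lower bound for $\nu\leq1$.
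\item $\norm{S(t,s)\theta-\bar{S}(t,s)\theta}\leq\norm{v-\bar{v}}_{L^{\infty}}\int_{s}^{t}\norm{\nabla\bar{S}(t',s)\theta}dt'$.
\item \textup{(\cite{DE17})} Let $X$ and $Y$ start from $x$ and solve $dX=-v(t-\tau,X)d\tau+\sqrt{2\nu}\,d\beta$ with two independent standard Brownian motions. Then
\begin{equation*}
\norm{\theta}^{2}-\norm{S(t,s)\theta}^{2}=\frac12\int_{\T^{2}}\E[\lvert\theta(X(t-s))-\theta(Y(t-s))\rvert^{2}]dx.
\end{equation*}
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is the energy identity together with Poincar\'e's inequality. By (1), the integral in (2) is bounded in $L^{2}$ uniformly in time, and parabolic regularity on unit time intervals bounds its derivatives. Part (3) is Duhamel's formula. For (4), the Feynman--Kac formula gives $S(t,s)\theta(x)=\E[\theta(X(t-s))]$, so half the expectation in (4) is the variance of $\theta(X(t-s))$. The stochastic flow preserves Lebesgue measure, whence $\int_{\T^{2}}\E[\theta(X(t-s))^{2}]dx=\norm{\theta}^{2}$.
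\end{proof}

\begin{lemma}\label{Lemma A.2}
Let $l$ be uniform on $\{0,\dots,M-1\}$, let $\alpha\in\R$, and let $I$ be an interval with $\lvert I\rvert\leq1$. Then $\PP(\cos(2\pi l/M+\alpha)\in I)\leq\lvert I\rvert^{\frac12}+2/M$.
\end{lemma}

\begin{proof}
The preimage of $I$ under the cosine consists, modulo $2\pi$, of at most two arcs. Each has length at most $\arccos(1-\lvert I\rvert)\leq\pi\lvert I\rvert^{\frac12}$, and therefore contains at most $\frac{M}{2}\lvert I\rvert^{\frac12}+1$ of the $M$ points.
\end{proof}

\begin{lemma}\label{Lemma A.3}
For all $\theta\in L_{0}^{2}$,
\begin{equation*}
\iint_{\{\tn{y_{2}-y_{2}'}\geq\frac14\}}\lvert\theta(y)-\theta(y')\rvert^{2}dy\,dy'\geq\tfrac13\norm{\theta}^{2}.
\end{equation*}
\end{lemma}

\begin{proof}
By Plancherel's theorem the left side equals
\begin{equation*}
\sum_{k\in\Z^{2}\setminus\{0\}}\lvert\hat{\theta}(k)\rvert^{2}\Big(1-2\int_{0}^{1}\int_{1/4}^{3/4}\cos(2\pi k\cdot r)\,dr_{2}\,dr_{1}\Big).
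\end{equation*}
The double integral vanishes if $k_{1}\neq0$ and has modulus at most $1/\pi$ otherwise. Finally, $1-2/\pi>1/3$.
\end{proof}

\end{document}
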